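\documentclass{amsart}

\usepackage{amsfonts,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator*{\Res}{Res}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\modm}{\mathcal{M}}
\newcommand{\mbar}{\overline{\mathcal{M}}}

\begin{document}

\title{Odd cohomology of the moduli space of curves in low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rational cohomology of the moduli space $\modm_g$ of smooth curves is generated by kappa classes in degrees up to about $2g/3$. The known infinite families of non-tautological classes begin in degree $2g-2$, and those of odd degree lie near or above $3g$. We prove that $H^k(\modm_g,\bq)\neq0$ for every $g\geq4$ and every odd $k$ with $g\leq k\leq 2g-3$. For odd $k\geq g-1$ we bound the dimension of this group from below by the dimension of the space of cusp forms of weight $2g+1-k$. The classes come from 3-spin relations whose interior terms cancel, and are detected by a residue calculation on a family of spectral curves.
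\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The rational cohomology of the moduli space $\modm_g$ of smooth genus $g$ curves is also the cohomology of the mapping class group, and the ring of characteristic classes of surface bundles. In degrees at most $(2g-2)/3$ it is a polynomial ring in the classes $\kappa_m\in H^{2m}(\modm_g,\bq)$, by Harer stability and the theorem of Madsen and Weiss \cite{MWe,Wah}. The subring generated by these classes is the tautological ring. The Euler characteristic computed by Harer and Zagier \cite{HZa} shows that for large $g$ almost all of the cohomology lies outside this subring, but it does not say in which degrees. Deciding which groups $H^k(\modm_g,\bq)$ are non-zero is a basic open problem---see \cite[Section 9]{Mar} and \cite{PWi2}.

The first odd class was found by Tommasi \cite{Tom} in $H^5(\modm_4,\bq)$. Bergstr\"om and Wennink \cite{BWe} recently determined the cohomology of $\modm_5$ by computer, and found odd classes exactly in degrees $5$ and $7$. For large $g$ there are two main sources of non-tautological classes. Graph complexes compute the weight $w$ part of compactly supported cohomology for small $w$, by work of Chan, Galatius and Payne \cite{CGP} and of Payne and Willwacher \cite{PWi2,PWi11}. The first infinite families of non-zero odd groups were obtained in this way in \cite{PWi2}. For weight reasons such classes have degree at least $3g-3-w/2$. Loci of double covers give non-tautological algebraic classes \cite{ACC,vZe}, in even degrees at least $2g-2$. We know of no earlier construction, for infinitely many $g$, of non-tautological classes of degree less than $2g-2$.

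In this paper we settle the non-vanishing problem in all odd degrees between $g$ and $2g-3$.

\begin{theorem} \label{nonzero}
Let $g\geq4$. Then $H^k(\modm_g,\bq)\neq0$ for every odd $k$ with
\[ g\leq k\leq 2g-3.\]
\end{theorem}

For $g=4$ and $g=5$ this accounts for all of the odd cohomology. For every $g\geq4$ it shows that the first non-tautological class has degree at most $g+1$. The next theorem gives a lower bound on the dimension, and reaches one degree lower. Denote by $S_m$ the space of cusp forms of weight $m$ for $SL_2(\bz)$.

\begin{theorem} \label{cusp}
Let $g\geq 4$ and let $k\geq g-1$ be odd. Then
\[ \dim H^k(\modm_g,\bq)\geq\dim S_{2g+1-k}.\]
In particular $H^{g-1}(\modm_g,\bq)\neq0$ for $g=10$ and for all even $g\geq14$.
\end{theorem}

Both theorems hold with $H^k(\modm_g,\bq)$ replaced by its graded piece of weight $k+1$. Cusp forms enter only as a way to count monomials in two variables of weights $2$ and $3$.

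A relation among boundary classes of $\mbar_g$ is the residue of an odd class on $\modm_g$. This is the part of Deligne's weight spectral sequence responsible for the odd classes in \cite{BWe}. The 3-spin relations of Pandharipande, Pixton and Zvonkine \cite{PPZ} have an interior term and boundary terms, so one needs combinations of them in which the interior term cancels and some boundary term does not. We prove that such combinations exist by duality, without writing them down.

In Section~\ref{sec:rel} we express the 3-spin relations as the cancellation of poles when two branch points of a spectral curve collide. We then evaluate their coefficient on the divisor of elliptic tails. This reduces both theorems to showing that certain explicit poles cannot be cancelled by expressions which are local at the branch points. In Section~\ref{sec:res} we construct an obstruction to such a cancellation, in the form of a one-dimensional integral, and compute it. The final section compares the results with what is known about the Faber-Zagier relations.

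\section{Relations on $\mbar_g$} \label{sec:rel}

Fix $g\geq4$ and $k=2d-1$ with $g-1\leq k\leq 2g-3$. (Theorem~\ref{cusp} is empty for larger $k$.) Put
\[ N=2-2g,\qquad e=g-1-d,\qquad r=2d+1-g=g-1-2e.\]
Thus $e\geq0$ and $r\geq1$, and $k\geq g$ exactly when $r\geq2$. Cohomology has complex coefficients from now on.

\subsection{Functionals of a spectral curve}

Let $x$ and $y$ be holomorphic functions on a Riemann surface, and let $p$ be a non-degenerate critical point of $x$. Choose a local coordinate $s$ with $x=x(p)+\frac12s^2$. For a differential $\phi=\sum\phi_js^jds$ holomorphic at $p$ define
\[ \langle\phi\rangle_p=\sum_{j\geq0}(2j-1)!!\,\phi_{2j}z^j\in\bc[[z]].\]
For $f$ holomorphic at $p$ we have
\begin{equation} \label{parts}
\langle f\,dx\rangle_p=z\langle df\rangle_p.
\end{equation}
Write $\langle dy\rangle_p=\sum T_jz^j$. Given also a point $q$ with $x(q)=x(p)$ and a path from $p$ to $q$, define
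\[ D_j=\frac1{j!}\int_p^q\big(x(p)-x\big)^j\,dy,\qquad j\geq0.\]

\begin{definition}
Give $T_j$ and $D_j$ weight $j$. A {\em local functional} is an expression $F=T_0^Nf(T_1/T_0,T_2/T_0,\dots)$ with $f$ a homogeneous polynomial of weight $d$. A {\em chord functional} is an expression $G=D_0^Nf(D_1/D_0,D_2/D_0,\dots)$ with $f$ a homogeneous polynomial of weight $e$. Denote the space of chord functionals by $\cc$.
\end{definition}

Functionals of either kind are independent of coordinates, and
\begin{equation} \label{scale}
(x,y)\mapsto(\mu x+\text{const},\,\nu y)\quad\text{multiplies them by}\quad\mu^e\nu^N.
\end{equation}
For the rest of this section we take
\begin{equation} \label{cubic}
x=\tfrac13t^3-\epsilon t,\qquad p=\pm\sqrt\epsilon,\qquad q=-2p,
\end{equation}
with $\epsilon$ small, and $y(t)$ holomorphic near $t=0$ with $y'(0)\neq0$. The sum of a functional over the two values of $p$ is meromorphic in $\epsilon$. The order of its pole at $\epsilon=0$ is bounded independently of $y$.

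\begin{definition} \label{remov}
A chord functional $G$ is {\em removable} if there is a local functional $F$ such that $\sum_p(G-F)$ is holomorphic at $\epsilon=0$ for every such $y$. Denote the subspace of removable functionals by $\cc_0\subset\cc$.
\end{definition}

The aim of this section is to prove the following.

\begin{proposition} \label{reduce}
$\dim\mathrm{Gr}^W_{2d}H^{2d-1}(\modm_g)\geq\dim\cc/\cc_0$.
\end{proposition}

\subsection{3-spin classes}

For $T\in\bc[[z]]$ with $T(0)\neq0$ define
\[ \ck_{h,n}(T)=T(0)^{2-2h-n}\exp\Big(-\sum_{m>0}\kappa_m\,[z^m]\log T\Big)\in H^*(\mbar_{h,n}).\]
Let $\pi$ forget the last point. Since $\kappa_m=\pi^*\kappa_m+\psi_{n+1}^m$, we have $\ck_{h,n+1}(T)=\pi^*\ck_{h,n}(T)/T(\psi_{n+1})$. Hence for any $S\in\bc[[z]]$
\begin{equation} \label{push}
\pi_*\big(\ck_{h,n+1}(T)\,\psi_{n+1}S(\psi_{n+1})\big)=\frac{d}{d\theta}\Big|_{\theta=0}\ck_{h,n}(T-\theta S).
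\end{equation}
This is the infinitesimal form of the description of kappa classes by extra marked points \cite{MZo}. It remains true after multiplication by monomials in $\psi_1,\dots,\psi_n$, because $\psi_{n+1}\psi_i=\psi_{n+1}\pi^*\psi_i$.

For critical points $p,p'$ of \eqref{cubic} define the power series
\[ V_{p,p'}(z,z')=\frac{\delta_{p,p'}-\langle dt\rangle_p(z)\langle t\,dt\rangle_{p'}(z')-\langle t\,dt\rangle_p(z)\langle dt\rangle_{p'}(z')}{z+z'}.\]
Define $\Omega^y_{g,n}(\phi_1,\dots,\phi_n)\in H^*(\mbar_{g,n})$ as a sum over stable graphs, and over labelings of their vertices by critical points, as follows.
\begin{itemize}
\item A vertex labeled $p$ carries $\ck(\langle dy\rangle_p)$.
\item The $i$th leg, at a vertex labeled $p$, carries $\langle\phi_i\rangle_p(\psi_i)$.
\item An edge between vertices labeled $p$ and $p'$ carries $V_{p,p'}(\psi,\psi')$.
\end{itemize}
The product is pushed forward by the gluing map and divided by the order of the automorphism group of the graph. The sum does not depend on the signs of the coordinates $s$, and is meromorphic in $\epsilon$. This way of writing a Givental graph sum in terms of a spectral curve comes from \cite{DOSS,Eyn}.

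\begin{theorem}[\cite{PPZ}] \label{ppz}
For $y=t$ and $\phi_i\in\{dt,t\,dt\}$, the class $\Omega^t_{g,n}(\phi_1,\dots,\phi_n)$ is polynomial in $\epsilon$.
\end{theorem}

To compare with \cite{PPZ}, put $a_m=\frac{(6m)!}{(2m)!(3m)!}$. Then
\[ \langle dt\rangle_p=\frac1{\sqrt{2p}}\sum_m a_m\Big(\frac{z}{576p^3}\Big)^m,\qquad
\langle t\,dt\rangle_p=\frac p{\sqrt{2p}}\sum_m\frac{1+6m}{1-6m}a_m\Big(\frac{z}{576p^3}\Big)^m.\]
These series are the entries of the inverse $R$-matrix of the $A_2$ Frobenius manifold, from the flat basis to the basis of normalised idempotents, up to a rescaling of $z$. The rescaling multiplies each homogeneous part of the graph sum by a non-zero constant. So Theorem~\ref{ppz} restates the formula of \cite{PPZ} for the shifted Witten 3-spin class, which is polynomial in the shift by its definition.

\begin{lemma} \label{hol}
For every $y$ with $y'(0)\neq0$, the class $\Omega^y_{g,0}$ is holomorphic at $\epsilon=0$.
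\end{lemma}
\begin{proof}
By rescaling and approximation we may assume $y=t-f$, with $f$ a polynomial and $f'(0)=0$. Apply \eqref{push} at the vertices, $m$ times. A vertex that becomes unstable on forgetting a point contributes nothing, since $\psi$ vanishes on $\mbar_{0,3}$. This gives
\[ \frac{d^m}{d\theta^m}\Big|_{\theta=0}\Omega_{g,0}^{t-\theta f}=\pi^{(m)}_*\big(\psi_1\cdots\psi_m\,\Omega^t_{g,m}(df,\dots,df)\big),\]
where $\pi^{(m)}$ forgets all $m$ points. By \eqref{parts} and $dx=(t^2-\epsilon)dt$, the series $\langle df\rangle_p$ is a combination of $\langle dt\rangle_p$ and $\langle t\,dt\rangle_p$ with coefficients in $\bc[\epsilon,z]$ independent of $p$. So the right hand side is polynomial in $\epsilon$ by Theorem~\ref{ppz}. The coefficient of a negative power of $\epsilon$ in $\Omega_{g,0}^{t-\theta f}$ is an entire function of $\theta$, because $f'(0)=0$. Its Taylor series vanishes, hence so does its value at $\theta=1$.
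\end{proof}

\subsection{Relation between elliptic tails and chord functionals}

Let $\modm_g^+\subset\mbar_g$ be the union of $\modm_g$ and the stratum $\Delta\cong\modm_{g-1,1}\times\modm_{1,1}$. It is open, and $i:\Delta\to\modm_g^+$ is a smooth closed divisor. Since $\modm_{1,1}$ has the cohomology of a point, $H^*(\Delta)=H^*(\modm_{g-1,1})$. Only two graphs contribute on $\modm_g^+$:
\begin{equation} \label{two}
\Omega^y_{g,0}\big|_{\modm_g^+}=\sum_p\ck_{g,0}(\langle dy\rangle_p)+i_*\rho,\qquad
\rho=\sum_p\ck_{g-1,1}(\langle dy\rangle_p)\,\xi_p(\psi_1),
\end{equation}
where $\xi_p(z)=\sum_{p'}V_{p,p'}(z,0)/\langle dy\rangle_{p'}(0)$.

\begin{lemma} \label{edge}
We have
\[ \xi_p=\Big\langle\varpi-\frac{ds}{T_0s^2}\Big\rangle_p\qquad\text{for}\qquad\varpi=\sum_{p'}\frac{dt}{y'(p')(t-p')^2}.\]
\end{lemma}
\begin{proof}
Put $\theta_{p'}=\langle dt\rangle_{p'}(0)$, so that $\langle dy\rangle_{p'}(0)=y'(p')\theta_{p'}$. Since $(t+p')dt=dx/(t-p')$ and $\langle dx/s\rangle_p=1$,
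\[ zV_{p,p'}(z,0)=\delta_{p,p'}-\theta_{p'}\langle(t+p')dt\rangle_p=\Big\langle\Big(\frac{\delta_{p,p'}}{s}-\frac{\theta_{p'}}{t-p'}\Big)dx\Big\rangle_p.\]
The function multiplying $dx$ is holomorphic at $p$. Apply \eqref{parts} and sum over $p'$.
\end{proof}

We test $\rho$ against $\lambda_h\lambda_{h-1}$, where $h=g-1$. This class restricts to zero on each boundary divisor of $\mbar_{h,1}$ \cite{Fab}. The kernel of $H^*(\mbar_{h,1})\to H^*(\modm_{h,1})$ is spanned by pushforwards from the normalised boundary divisors \cite[8.2.8]{Del}. So integration against $\lambda_h\lambda_{h-1}$ is well defined on the subring of $H^*(\modm_{h,1})$ generated by kappa classes and $\psi_1$.

The integrals are given by Faber's formula, proven in \cite{GPa,Giv}, see also \cite{LXu}. For $j_i\geq1$ with $\sum j_i=h-2+n$,
\[ \int_{\mbar_{h,n}}\lambda_h\lambda_{h-1}\prod_{i=1}^n\psi_i^{j_i}=\frac{|B_{2h}|}{2^{2h-1}(2h)!}\cdot\frac{(2h-3+n)!}{\prod(2j_i-1)!!}.\]
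By the string equation and induction on $n$, this also holds when one $j_i$ is zero, with $(-1)!!=1$. When $T(0)=1$, \eqref{push} gives $\ck_{h,1}(T)=\sum_m\frac1{m!}\pi^{(m)}_*\prod_{i=2}^{m+1}\psi_i(1-T(\psi_i))$. Insert this into Faber's formula, sum the binomial series, and use
\[ y(s)-y(-s)=2\sum_jT_j\frac{s^{2j+1}}{(2j+1)!!}.\]
For $\phi$ holomorphic at $p$ the result is
\begin{equation} \label{faber}
\int_{\mbar_{h,1}}\lambda_h\lambda_{h-1}\,\ck_{h,1}(\langle dy\rangle_p)\,\langle\phi\rangle_p(\psi_1)=c_h\Res_{s=0}\frac{\phi}{(y(s)-y(-s))^{2h-1}},
\end{equation}
with $c_h\neq0$ depending only on $h$. By homogeneity it holds for any $T_0\neq0$.

Let $\chi=1+\sum_{j>0}\chi_jz^j$, where $\chi_j$ is a formal variable of weight $j$, and put $D_\chi=D_0+\sum\chi_jD_j$. Since $N<0$, the coefficients in $D_\chi^N$ of the monomials of weight $e$ in the $\chi_j$ form a basis of $\cc$. Define a linear map $G\mapsto K_G\in H^{2e}(\mbar_{h,1})$ by sending each of them to the coefficient of the same monomial in $\ck_{h,1}(\chi)$, and put
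\[ \ell_G(\,\cdot\,)=\int_{\mbar_{h,1}}\lambda_h\lambda_{h-1}K_G\cdot(\,\cdot\,).\]
This functional depends only on the component of its argument in $H^{2d-2}$.

\begin{lemma} \label{tail}
For each $G\in\cc$ there is a local functional $F$ such that, for all $y$,
\[ \ell_G(\rho)-(2g-3)c_h\sum_pG-\sum_pF\]
is holomorphic at $\epsilon=0$.
\end{lemma}
\begin{proof}
Put $y_j(t)=\frac1{j!}\int_0^t(x(t)-x)^jdy$ and $y_\chi=y_0+\sum\chi_jy_j$. Then $dy_j=y_{j-1}dx$, so $\langle dy_\chi\rangle_p=\chi\langle dy\rangle_p$ by \eqref{parts}. Also $y_\chi'(p)=y'(p)$ and $y_\chi(q)-y_\chi(p)=D_\chi$. Write $Y=y_\chi(s)-y_\chi(-s)$. By Lemma~\ref{edge} and \eqref{faber},
\begin{equation} \label{pair}
\frac1{c_h}\int_{\mbar_{h,1}}\lambda_h\lambda_{h-1}\ck_{h,1}(\chi)\rho=\sum_p\Res_{p}\frac{\varpi}{Y^{2g-3}}-\sum_p\Res_{p}\frac{ds}{T_0s^2Y^{2g-3}}.
\end{equation}
The last residue is $T_0^N$ times a polynomial of total weight $g-1$ in the $\chi_j$ and $T_j/T_0$. So its coefficients of weight $e$ in the $\chi_j$ are local functionals.

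For the first sum we use a contour enclosing both branch points, as in \cite{BEy}. Let $t_1,t_2,t_3$ be the three points over $x$, and consider
\[ \Theta=\sum_{m\neq n}\big(y_\chi(t_m)-y_\chi(t_n)\big)^{3-2g}\,\varpi(t_m),\]
expanded in the $\chi_j$. For small $\epsilon$ this is a meromorphic differential on a fixed small disk in the $x$-plane. Since $y$ is injective near $0$, it has poles only at the two critical values. Its integral around the boundary of the disk is holomorphic at $\epsilon=0$.

Over $x(p)$ we have, say, $t_1=t_2=p$ and $t_3=q$. The terms $(m,n)=(1,2),(2,1)$ contribute the residue $\Res_p\varpi/Y^{2g-3}$, and the terms with $m=3$ contribute nothing. The function $t_3(x(t))$ has zero derivative at $t=p$, so the terms $(1,3),(2,3)$ contribute
\[ \frac1{y'(p)}\frac{d}{dt}\Big|_{t=p}\big(y_\chi(t)-y_\chi(t_3(x(t)))\big)^{3-2g}=(3-2g)D_\chi^N.\]
Hence the first sum in \eqref{pair} differs from $(2g-3)\sum_pD_\chi^N$ by a holomorphic function. Now take coefficients of weight $e$.
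\end{proof}

\begin{proof}[Proof of Proposition~\ref{reduce}]
Let $R\subset H^{2d-2}(\Delta)$ be spanned by monomials in kappa classes and $\psi_1$, and let $R_0=R\cap\ker i_*$. The Gysin sequence
\[ H^{2d-1}(\modm_g)\to H^{2d-2}(\Delta)(-1)\stackrel{i_*}{\longrightarrow}H^{2d}(\modm_g^+)\]
shows that $\dim\mathrm{Gr}^W_{2d}H^{2d-1}(\modm_g)\geq\dim R_0$. It is therefore enough to prove that the kernel of the map $\cc\to R_0^*$, $G\mapsto\ell_G|_{R_0}$, lies in $\cc_0$.

If $\ell_G$ vanishes on $R_0$, then $\ell_G=\ell\circ i_*$ on $R$ for some linear functional $\ell$ on $H^{2d}(\modm_g^+)$. Apply $\ell$ to \eqref{two}. The first term gives $\sum_pF'$ for a local functional $F'$, so $\sum_pF'+\ell_G(\rho)$ is holomorphic by Lemma~\ref{hol}. By Lemma~\ref{tail}, $G$ is removable.
\end{proof}

\section{Residue structure} \label{sec:res}

\subsection{A family of spectral curves}

Fix $\alpha,\beta\in\bc^*$ with $\beta/\alpha\notin\br$, and consider the family
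\begin{equation} \label{family}
x=\alpha w^2+uw+\frac vw+\frac\beta{w^2},\qquad y=w^{1/2}+w^{-1/2}
\end{equation}
with parameters $(u,v)\in\bc^2$. The only zero of $dy$ is at $w=1$. It is a critical point of $x$ on the line $L=0$, where
\[ L=x'(1)=u-v+2\alpha-2\beta.\]
At a general point of this line $x$ has four distinct critical values. Indeed, as $u\to\infty$ along the line they are asymptotic to $\pm2u$, $-u^2/4\alpha$ and $-u^2/4\beta$.

We use two finite covers of the $(u,v)$-plane. On the first we choose a critical point $c\in\bc^*$ and put $\sigma=\frac12c^2x''(c)$. Then $(c,\sigma)$ are coordinates, and
\begin{equation} \label{cov1}
u=\frac\sigma c-3\alpha c-\frac\beta{c^3},\quad v=\sigma c-\alpha c^3-\frac{3\beta}c,\quad du\wedge dv=\frac{2\sigma}c\,d\sigma\wedge dc.
\end{equation}
A local functional $F$, evaluated at $c$, is a rational function on this cover with poles only along $\sigma=0$ and $c=1$.

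The second cover has coordinates $(P,\zeta)\in(\bc^*)^2$. We put $c=P/\zeta$ and $q=P\zeta$, and require
\begin{equation} \label{factor}
x-x(c)=w^{-2}(w-c)^2(w-q)\Big(\alpha w-\frac\beta{c^2q}\Big).
\end{equation}
Equivalently,
\begin{equation} \label{cov2}
u=-\alpha P\Big(\zeta+\frac2\zeta\Big)-\frac{\beta\zeta}{P^3},\qquad v=-\frac{\alpha P^3}\zeta-\frac\beta P\Big(2\zeta+\frac1\zeta\Big).
\end{equation}
Define $D_j$ by letting $w^{1/2}$ run from $c^{1/2}$ to $\zeta c^{1/2}$. The integrand has no residue, so $c^{1/2}D_j$ is a Laurent polynomial in $P$ and $\zeta$. We have
\[ D_0^2=\frac{(\zeta-1)^2(P-1)^2}{\zeta P}.\]
Hence a chord functional $G$ is a rational function on this cover with poles only along $\zeta=1$ and $P=1$.

On the curve $c=1$, which is $P=\zeta$, both $dx$ and $dy$ vanish at $c$. There we can define
\[ D_{-1}=\frac{dy}{dx}(q)-\frac{dy}{dx}(1),\qquad\partial G=\sum_{j\geq0}D_{j-1}\frac{\partial G}{\partial D_j}.\]
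Finally, define the vector field
\[ E=(u-4\alpha)\frac\partial{\partial u}+(v-4\beta)\frac\partial{\partial v}.\]

\begin{lemma} \label{euler}
Over a general point of $L=0$, we have $(E+r)F=0$ and $(E+r)G=0$ if $c\neq1$, while $(E+r)G=-4\sigma\,\partial G$ if $c=1$.
\end{lemma}
\begin{proof}
Both covers are unramified over such a point, and $q$ is not a critical point, so $q\neq1$. Let $X=w\frac{w+1}{w-1}\frac\partial{\partial w}$. When $L=0$ the function $Xx$ is a Laurent polynomial, and expansion at $0$ and $\infty$ gives
\[ (E+X)x=2x+\text{const},\qquad(E+X)y=\tfrac12y.\]
If $c\neq1$ then $X$ is an infinitesimal change of coordinate near $c$, and near a path from $c$ to $q$ avoiding $1$. It has no effect on $F$ or $G$. By \eqref{scale}, $E$ then acts on both as multiplication by $2e+\frac12N=-r$.

Now let $c=1$ and put $f=x(c)-x$. Since $(Xx)(1)=2x''(1)=4\sigma$, we have $Ef=2f-4\sigma+Xx$. Also $(Xx)\,dy=(Xy)\,dx=-\frac12y\,df$, and $f$ vanishes at $c$ and $q$. For $j\geq1$, integration by parts gives
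\[ ED_j=(2j+\tfrac12)D_j-4\sigma D_{j-1}.\]
This also holds for $j=0$. Indeed $Eq=(Ef)(q)/x'(q)$, so $ED_0=\frac12y(q)-4\sigma\frac{dy}{dx}(q)$, and $\frac12y(1)=1=4\sigma\frac{dy}{dx}(1)$. The claim follows by the chain rule.
\end{proof}

\subsection{Residues along two fibrations}

For a function $\Phi$ on either cover, define
\begin{align} \label{omega}
\omega(\Phi)&=\frac{(E+r)\Phi}L\,du\wedge dv\\
&=\frac1L\Big(d\Phi\wedge\big((u-4\alpha)dv-(v-4\beta)du\big)+r\Phi\,du\wedge dv\Big).\nonumber
\end{align}
The second expression shows that $\omega(\Phi)$ is holomorphic wherever $\Phi$ is holomorphic and $L\neq0$. If $f$ is a coordinate, we can write a 2-form as $df\wedge\phi$ and take the residue of $\phi$ on each level curve of $f$. Multiplying by $df$ gives a differential in $f$, which we call the residue {\em at fixed $f$}.

\begin{lemma} \label{infty}
Suppose that in coordinates $(\lambda,m)$ the functions $u/\lambda$, $v/\lambda$, $\lambda/L$ and $\lambda^r\Phi$ are holomorphic at $\lambda=\infty$. Then $\omega(\Phi)$ has no residue at $\lambda=\infty$ at fixed $m$.
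\end{lemma}
\begin{proof}
Write $u\sim\lambda u_0(m)$, $v\sim\lambda v_0(m)$ and $\Phi\sim\lambda^{-r}\Phi_0(m)$. The two terms in the bracket in \eqref{omega} have leading parts $\mp r\lambda^{1-r}\Phi_0(u_0v_0'-v_0u_0')\,d\lambda\wedge dm$, which cancel. So $\omega(\Phi)=O(\lambda^{-r-1})\,d\lambda\wedge dm$, and $r\geq1$.
\end{proof}

\begin{proposition} \label{resF}
For a local functional $F$, the residue of $\omega(F)$ along $\sigma=0$ at fixed $c$ is zero.
\end{proposition}
\begin{proof}
By \eqref{cov1}, $x-x(c)=\frac{(w-c)^2}{cw}(\sigma+f)$ with $f=\alpha c(w-c)+\frac\beta c(\frac1w-\frac1c)$. Up to a constant, $T_j$ is the residue of $(x-x(c))^{-j-1/2}dy$ at $c$, which is the finite sum
\[ \sum_{n\geq0}\binom{-j-\frac12}n\sigma^{-j-n-1/2}\Res_{w=c}\frac{f^n(cw)^{j+1/2}}{(w-c)^{2j+1}}\,dy.\]
The differential here is rational in $w$. For $n<j$ it is regular at $0$ and $\infty$, so its residue vanishes. Hence $T_j/T_0=O(\sigma^{-2j})$ as $\sigma\to\infty$, and
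\[ F=O(\sigma^{g-1-2d})=O(\sigma^{-r}).\]
For general $c$, the function $L$ is linear and non-constant in $\sigma$. Its zero is not a pole of $\omega(F)$ by Lemma~\ref{euler}, and there is no residue at $\sigma=\infty$ by Lemma~\ref{infty}. The residue theorem gives the result.
\end{proof}

\begin{proposition} \label{resG}
For a chord functional $G$, the residue of $\omega(G)$ along $\zeta=1$ at fixed $P$ equals, up to sign, the differential $4\sigma\,\partial G\,d\sigma$ on the curve $P=\zeta$.
\end{proposition}
\begin{proof}
Fix a general $P$, and let $\lambda=\zeta^{\pm1}$ tend to $\infty$. By \eqref{cov2}, $u$ and $v$ are $O(\lambda)$ and $L$ has order exactly $\lambda$. The path from $c$ to $q$ can be chosen so that $w^{\pm1}=O(\lambda)$ along it and $\int|dy|=O(|\lambda|^{1/2})$. Then $x=O(\lambda^2)$ on the path, so $D_j=O(|\lambda|^{2j+1/2})$. Since $D_0$ has order exactly $|\lambda|^{1/2}$, we get $G=O(\lambda^{2e+N/2})=O(\lambda^{-r})$. By Lemma~\ref{infty} there is no residue at $\zeta=0$ or $\infty$.

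The polynomial $\zeta L$ is quadratic in $\zeta$. One root is $\zeta=P$, which is $c=1$, and it is simple because $L=-2\sigma(c-1)+O((c-1)^2)$. The other root is then also simple, and it is not a pole of $\omega(G)$ by Lemma~\ref{euler}. So the residue at $\zeta=1$ is minus the residue along $c=1$. By \eqref{cov1} the latter is $\pm(E+r)G\,d\sigma$, and Lemma~\ref{euler} completes the proof.
\end{proof}

On the curve $P=\zeta$, define
\begin{equation} \label{psi}
\Psi_G(\alpha,\beta)=\int_{\zeta=-\infty}^{\zeta=0}\sigma\,\partial G\,d\sigma.
\end{equation}
From \eqref{factor} we have on this curve
\begin{equation} \label{oncurve}
\begin{gathered}
D_0=\frac{(\zeta-1)^2}\zeta,\qquad\sigma=(1-\zeta^2)(\alpha-\beta\zeta^{-2}),\\
D_{-1}=\frac1{2(\alpha\zeta^2-\beta\zeta^{-2})(\zeta-\zeta^{-1})}-\frac1{4\sigma}.
\end{gathered}
\end{equation}
The denominators of $D_{-1}$ cancel against $\sigma\,d\sigma$. So the integrand of \eqref{psi} is a homogeneous polynomial in $\alpha,\beta$ of degree $e+1$, and its only pole in $\bc^*$ is at $\zeta=1$. As $\lambda=\zeta^{\pm1}\to\infty$ we have $D_j=O(\lambda^{4j+1})$ for $j\geq0$ and $D_{-1}=O(\lambda^{-2})$, so the integrand is $O(\lambda^{1-2r})\,d\zeta/\zeta$. Thus \eqref{psi} converges and defines a homogeneous polynomial of degree $e+1$.

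\subsection{The obstruction}

The residues in Propositions~\ref{resF} and \ref{resG} are taken along the same divisor, using different fibrations. After integration along the divisor, the choice of fibration matters only at the endpoints.

\begin{proposition} \label{obs}
Let $G$ be removable. If $r\geq2$ then $\Psi_G=0$. If $r=1$ then $\Psi_G$ is a linear combination of $\alpha^{e+1}$ and $\beta^{e+1}$.
\end{proposition}
\begin{proof}
Let $F$ be as in Definition~\ref{remov}. We work in the coordinates $(P,\zeta)$, near the compact arc $I=[-\infty,0]\times\{1\}\subset\mathbb{P}^1\times\bc$.

At an interior point of $I$ we have $c=q=P<0$ and $y'(c)\neq0$. Since $\beta/\alpha\notin\br$, the function \eqref{factor} has a zero of order exactly three at $c$, and
\[ L=(c-1)^2\big(\alpha(c+2)-\beta c^{-3}(2c+1)\big)\neq0.\]
Near such a point $\sigma$ is $\zeta-1$ times a unit, so $(c,\sigma)$ are also coordinates. The function $x'/(w-c)$ has a unique zero $c'$ near $c$, and $(x-x(c'))/(w-c')^2$ has a unique zero $q'$ near $c$. The map $(c,q)\mapsto(c',q')$ defines a holomorphic involution $\iota$. It preserves $u$ and $v$, and fixes $\zeta=1$ pointwise.

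The family \eqref{cubic} is a versal deformation of $t^3$ \cite{AGV}. So there is a local coordinate $t$ near $c$, holomorphic in the parameters, in which $x$ has the form \eqref{cubic} up to an additive constant. Removability therefore says that $(G-F)+\iota^*(G-F)$ is holomorphic. Hence
\begin{equation} \label{sym}
\omega(G-F)+\iota^*\omega(G-F)\quad\text{is holomorphic near the interior of }I.
\end{equation}

Next consider the endpoint $P=\infty$. Put $w=P\tilde w$. Then
\begin{align*}
P^{-2}(x-x(c))&=\tilde w^{-2}(\tilde w-\zeta^{-1})^2(\tilde w-\zeta)(\alpha\tilde w-\beta\zeta P^{-4}),\\
P^{-1/2}y&=\tilde w^{1/2}+P^{-1}\tilde w^{-1/2}.
\end{align*}
These functions are holomorphic near $(\tilde w,P,\zeta)=(1,\infty,1)$. At that point the first has a zero of order three in $\tilde w$, and the second has non-zero derivative. So $\iota^*P/P$ extends holomorphically to $P=\infty$. By \eqref{scale} so do $P^rF$ and $P^rG$, away from $\zeta=1$. By \eqref{cov2}, $u/P$, $v/P^3$ and $P^3/L$ are holomorphic there too. It follows that for $\Phi=F$ or $G$
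\[ \omega(\Phi)=H_\Phi(P,\zeta)\,\frac{dP}P\wedge d\zeta,\]
with $P^{r-1}H_\Phi$ holomorphic at $P=\infty$ for $\zeta\neq1$ near $1$. Thus $H_\Phi(\infty,\zeta)=0$ if $r\geq2$.

None of these limits at $P=\infty$ involves $\beta$, and the limits of $P^{-2}(x-x(c))$, $u/P$, $v/P^3$ and $L/P^3$ are proportional to $\alpha$. So the limit of $\iota^*P/P$ depends only on $\zeta$, and for $r=1$ so does $\alpha^{-e-1}H_\Phi(\infty,\zeta)$. The substitution $w\mapsto1/w$ exchanges $(\alpha,u)$ with $(\beta,v)$, inverts $P$ and $\zeta$, and preserves $\omega$. So the same statements hold at $P=0$ with $\beta$ in place of $\alpha$.

Let $m$ be holomorphic on a neighbourhood of $I$, with $m=1$ on $\zeta=1$, and put $f=Pm$. Then $(f,\zeta)$ are coordinates near $I$. For small $\delta>0$ define
\[ J_R(\Phi,f)=\int\omega(\Phi)\qquad\text{over}\qquad\{-R\leq f\leq-1/R,\ |\zeta-1|=\delta\}.\]
Up to a fixed sign, this is $2\pi i$ times the integral over $[-R,-1/R]$ of the residue along $\zeta=1$ at fixed $f$. For each $\zeta$ on the circle, the path $-R\leq f\leq-1/R$ in the $P$-plane is close to the segment $[-R,-1/R]$. Their ends are joined by short arcs along which $\log P$ changes by $-\log m$. By Cauchy's theorem in $P$,
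\begin{equation} \label{ends}
\lim_{R\to\infty}\big(J_R(\Phi,f)-J_R(\Phi,P)\big)=\pm\oint_{|\zeta-1|=\delta}\Big[H_\Phi\log m\Big]_{P=0}^{P=\infty}d\zeta.
\end{equation}

We use three choices of $f$. Propositions~\ref{resF} and \ref{resG} give
\[ J_R(F,c)=0,\qquad\lim_{R\to\infty}J_R(G,P)=\pm8\pi i\,\Psi_G.\]
The function $f_0=P\sqrt{\iota^*P/P}$ is invariant under $\iota$. So $\omega(G-F)$ and $\iota^*\omega(G-F)$ have the same residue at fixed $f_0$, and this residue is zero by \eqref{sym}. Therefore
\[ J_R(G,f_0)=J_R(F,f_0).\]
Combining these three equations expresses $\Psi_G$ as a combination of terms \eqref{ends}, with $m=\zeta^{-1}$ or $m=\sqrt{\iota^*P/P}$. Each of them vanishes if $r\geq2$, and is a constant linear combination of $\alpha^{e+1}$ and $\beta^{e+1}$ if $r=1$. Since $\Psi_G$ is a polynomial, the conclusion holds for all $\alpha,\beta$.
\end{proof}

\subsection{Proof of Theorems~\ref{nonzero} and \ref{cusp}}

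It remains to find chord functionals that violate Proposition~\ref{obs}. We use two calculations from Section~\ref{calc}. On the curve $P=\zeta$ put
\[ a=\alpha\zeta^2,\quad b=\beta\zeta^{-2},\quad A=a+b,\quad B=a-b,\quad\eta=\frac{\zeta+1}{\zeta-1},\]
\[ \gamma_1=\tfrac23A-B\eta,\qquad\gamma_2=\tfrac43A^2-B^2,\qquad\gamma_3=\tfrac{16}{27}A^3-\tfrac23AB^2.\]
Give $\gamma_j$ weight $j$. Lemma~\ref{exact} assigns to each polynomial $\phi(\gamma_1,\gamma_2,\gamma_3)$ of weight $e-4$ a chord functional $G_\phi$, linear in $\phi$, such that
\begin{equation} \label{key}
\Psi_{G_\phi}=-120(\alpha-\beta)\int_{-\infty}^0\frac{(a-b)^4\,\phi(\gamma_1,\gamma_2,\gamma_3)}{D_0^{2r+2e+3}}\,\frac{d\zeta}\zeta.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{cusp}]
Let $\phi$ involve only $\gamma_2$ and $\gamma_3$, and write
\[ (a-b)^4\phi=\sum_{j=0}^e\phi_ja^jb^{e-j},\qquad\text{so that}\qquad\sum_j\phi_j=0.\]
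On the negative real axis $D_0<0$, and $2r+2e+3$ is odd. Hence \eqref{key} gives
\[ \Psi_{G_\phi}=-120(\alpha-\beta)\sum_{j=0}^em_j\phi_j\alpha^j\beta^{e-j},\qquad m_j=\int_{-\infty}^0\frac{\zeta^{4j-2e}}{D_0^{2r+2e+3}}\frac{d\zeta}\zeta>0.\]
Suppose that $G_\phi$ is removable. By Proposition~\ref{obs}, $\Psi_{G_\phi}$ is a multiple of $\alpha^{e+1}-\beta^{e+1}$, so $m_j\phi_j$ is independent of $j$. Together with $\sum\phi_j=0$ and $m_j>0$, this forces all $\phi_j$ to vanish. Since $\gamma_2$ and $\gamma_3$ are algebraically independent, $\phi=0$.

Thus $\dim\cc/\cc_0$ is at least the number of monomials in $\gamma_2,\gamma_3$ of weight $e-4$. This is the dimension of the space of modular forms of weight $2e-8$, which equals $\dim S_{2e+4}$. Since $2e+4=2g+1-k$, the theorem follows from Proposition~\ref{reduce}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonzero}]
Here $r\geq2$. Theorem~\ref{cusp} covers all $e$ except $e=0,1,2,3,5$. In those cases Lemma~\ref{small} gives a chord functional with $\Psi_G\neq0$. It is not removable by Proposition~\ref{obs}, and Proposition~\ref{reduce} applies.
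\end{proof}

\subsection{Chord integral calculations} \label{calc}

We stay on the curve $P=\zeta$. With $t=w^{1/2}$, equation \eqref{factor} gives
\begin{equation} \label{chord}
D_j=\frac1{j!}\int_1^\zeta(t-t^{-1})^{2j+1}\,U(t^2/\zeta^2)^j\,\frac{dt}t,\qquad U(\varrho)=(1-\varrho)(a-b/\varrho).
\end{equation}

\begin{lemma} \label{closed}
For $j\geq0$ we have $\displaystyle D_j=\frac{(-1)^jj!}{(4j+1)!!}\,D_0^{2j+1}Q_j$, where
\[ Q_j=[z^j]\frac{(1-B\eta z)^{4j+2}}{(1-2Az+B^2z^2)^{j+1}}=[z^j]\frac{(1+\gamma_1z)^{4j+2}}{(1-\gamma_2z^2-\gamma_3z^3)^{j+1}}.\]
\end{lemma}
\begin{proof}
The first expression for $Q_j$ is minus the residue at $n=\infty$ of
\[ \frac{(n-B\eta)^{4j+2}\,dn}{(n^3-2An^2+B^2n)^{j+1}},\]
and the shift $n\mapsto n+\frac23A$ turns it into the second.

Regard $a,b,\zeta$ as independent variables. Both sides of the formula for $D_j$ are Laurent polynomials in $\zeta$ with exponents between $-2j-1$ and $2j+1$, and both vanish to order at least $2j+2$ at $\zeta=1$. A non-zero combination of $2j+2$ powers of $\zeta$ cannot vanish to that order. So it is enough to compare the coefficients of the even powers $\zeta^{-2l}$, $|l|\leq j$.

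Put $U_l=[\varrho^l]U^j$. In \eqref{chord} the even powers come from the lower limit of integration, and the coefficient of $\zeta^{-2l}$ is
\begin{equation} \label{even}
-\frac{U_l}{j!}\sum_{n=0}^{2j+1}\frac{(-1)^n\binom{2j+1}n}{2l+2j+1-2n}=\frac{(-1)^{j+l+1}2^{2j+1}(2j+1)!\,U_l}{j!\,(2j+1+2l)!!\,(2j+1-2l)!!}.
\end{equation}
For the other side, use $D_0(1-B\eta z)^2=\big((1-Bz)\zeta^{1/2}-(1+Bz)\zeta^{-1/2}\big)^2$ and substitute
\[ \varrho=\Big(\frac{1-Bz}{1+Bz}\Big)^2,\qquad U(\varrho)=\frac{4B^2z(1-2Az+B^2z^2)}{(1-B^2z^2)^2},\qquad\frac{d\varrho}\varrho=\frac{-4B\,dz}{1-B^2z^2}.\]
The coefficient of $\zeta^{-2l}$ in $D_0^{2j+1}Q_j$ becomes
\[ \binom{4j+2}{2j+1+2l}4^jB^{2j+1}\Res_{\varrho=1}\frac{\varrho^{-l-1}d\varrho}{U^{j+1}}.\]
For $|b|<|a|$ this residue is $-[\varrho^l]U^{-j-1}$, expanded in $|b/a|<|\varrho|<1$. Euler's transformation
\[ {}_2F_1(j+1+l,j+1;l+1;\theta)=(1-\theta)^{-2j-1}\,{}_2F_1(l-j,-j;l+1;\theta)\]
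at $\theta=b/a$ says that
\[ B^{2j+1}[\varrho^l]U^{-j-1}=(-1)^l\frac{(j+l)!(j-l)!}{j!^2}\,U_l\]
for $l\geq0$. The symmetry $\varrho\mapsto b/(a\varrho)$ gives the same for $l<0$. After multiplication by $(-1)^jj!/(4j+1)!!$ we recover \eqref{even}.
\end{proof}

The first few polynomials are
\[ Q_1=6\gamma_1,\qquad Q_2=45\gamma_1^2+3\gamma_2,\qquad Q_3=364\gamma_1^3+56\gamma_1\gamma_2+4\gamma_3,\]
\[ Q_4=3060\gamma_1^4+765\gamma_1^2\gamma_2+90\gamma_1\gamma_3+15\gamma_2^2.\]
Let $C$ and $C'$ be the values of $n^3-2An^2+B^2n$ and its derivative at $n=B\eta$, so
\[ C=-\gamma_1^3+\gamma_1\gamma_2-\gamma_3,\qquad C'=3\gamma_1^2-\gamma_2.\]
Using $D_0=4/(\eta^2-1)$ and $\zeta-\zeta^{-1}=\eta D_0$, we can rewrite \eqref{oncurve} as
\begin{equation} \label{sigma}
\sigma=-\frac{D_0^2C}{4B^2},\qquad d\sigma=-2B\frac{d\zeta}\zeta,\qquad D_0D_{-1}=\frac{C'}{4C}.
\end{equation}

Now treat the $D_j$ as independent variables, and put $R_j=(-1)^j\frac{(4j+1)!!}{j!}D_j/D_0$. Then
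\begin{equation} \label{dR}
\partial R_j=-\frac{16j^2-1}jR_{j-1}-\frac{D_{-1}}{D_0}R_j,\qquad j\geq1.
\end{equation}
Define polynomials $\Gamma_1,\Gamma_2,\Gamma_3,Z$ in the $R_j$, of weights $1,2,3,4$, by the triangular system
\[ R_j=Q_j(\Gamma_1,\Gamma_2,\Gamma_3)\quad(j=1,2,3),\qquad R_4=Q_4(\Gamma_1,\Gamma_2,\Gamma_3)+Z.\]
By Lemma~\ref{closed}, on the curve we have $\Gamma_j=D_0^{2j}\gamma_j$ and $Z=0$.

\begin{lemma} \label{exact}
For $\phi$ of weight $e-4$, the chord functional $G_\phi=D_0^NZ\,\phi(\Gamma_1,\Gamma_2,\Gamma_3)$ satisfies \eqref{key}.
\end{lemma}
\begin{proof}
Since $Z=0$ on the curve, $\partial G_\phi=D_0^{N+2e-8}\phi(\gamma_1,\gamma_2,\gamma_3)\,\partial Z$ there. Differentiating the triangular system gives
\[ dZ=dR_4-\tfrac{45}2\Gamma_1\,dR_3-(10\Gamma_2-165\Gamma_1^2)\,dR_2-(420\Gamma_1^3-105\Gamma_1\Gamma_2+15\Gamma_3)\,dR_1.\]
By \eqref{dR} and \eqref{sigma},
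\begin{align*}
D_0^{-6}\partial Z&=\tfrac{15}2\big(23\gamma_1^3-5\gamma_1\gamma_2-4\gamma_3\big)+\frac{15C'}{4C}\big(15\gamma_1^4-12\gamma_1^2\gamma_2+6\gamma_1\gamma_3+\gamma_2^2\big)\\
&=-\frac{15}{4C}\big(\gamma_1^6-5\gamma_1^4\gamma_2+20\gamma_1^3\gamma_3-5\gamma_1^2\gamma_2^2+4\gamma_1\gamma_2\gamma_3+\gamma_2^3-8\gamma_3^2\big).
\end{align*}
With $n=B\eta$, the last bracket factorises as
\begin{align*}
(n^2-B^2)(n^4-4An^3&+6B^2n^2-4AB^2n+B^4)\\
&=B^5(\eta^2-1)\big(a(\eta-1)^4-b(\eta+1)^4\big)=64B^5D_0^{-3}(\alpha-\beta).
\end{align*}
Hence $\sigma\,\partial Z\,d\sigma=-120(\alpha-\beta)B^4D_0^5\,d\zeta/\zeta$. Finally $N+2e-3=-(2r+2e+3)$.
\end{proof}

\begin{lemma} \label{small}
If $r\geq2$ and $e\in\{0,1,2,3,5\}$, then $\Psi_G\neq0$ for some $G\in\cc$.
\end{lemma}
\begin{proof}
We evaluate the polynomial $\Psi_G$ at $(\alpha,\beta)=(1,0)$, using the variable $\tau=1/(1-\zeta)\in(0,1)$. Then $A=B=\zeta^2=(1-\tau)^2/\tau^2$, and
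\[ D_0=\frac{-1}{\tau(1-\tau)},\qquad\frac{d\zeta}\zeta=\frac{-d\tau}{\tau(1-\tau)},\]
\[ \gamma_1=\tfrac13\zeta^2(6\tau-1),\qquad C=4\zeta^6\tau^2(1-2\tau),\qquad C'=4\zeta^4\tau(3\tau-1).\]

For $e=5$ take $G=G_\phi$ with $\phi=\gamma_1$. By \eqref{key}, $\Psi_G(1,0)$ is a non-zero multiple of
\[ \int_0^1\tau^{2r+2}(1-\tau)^{2r+22}(6\tau-1)\,d\tau=\frac{4(r-1)}{2r+13}\int_0^1\tau^{2r+2}(1-\tau)^{2r+22}d\tau\neq0.\]

For $e\leq3$ take $G=D_0^N\Gamma_1^e$, and put $n=2r-1$, an odd number at least $3$. By \eqref{dR}, $\partial\Gamma_1=-\frac52-\Gamma_1D_{-1}/D_0$. So by \eqref{sigma}, $\Psi_G(1,0)$ is a non-zero multiple of the mean of
\[ (6\tau-1)^{e-1}\big(30e\,\tau(1-2\tau)+(n+5e+1)(3\tau-1)(6\tau-1)\big)\]
with respect to the weight $\tau^{n-1}(1-\tau)^{n+4e+2}$ on $(0,1)$. The mean of $\tau^j$ is $\prod_{l=0}^{j-1}\frac{n+l}{2n+4e+3+l}$. Up to positive factors we obtain
\[ \begin{array}{ll}
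e=0:&n-3,\\
e=1:&n^3+23n+84,\\
e=2:&8n^4+13n^3+574n^2+1031n-9438,\\
e=3:&16n^5+46n^4+2318n^3+242n^2-61086n+293760.
\end{array}\]
For $e=0$ we have $n=2g-3\geq5$. The polynomial for $e=1$ is positive. The polynomial for $e=2$ equals $-180$ at $n=3$ and is positive for $n\geq5$. For $e=3$ the only negative term is dominated by the constant term when $n=3$, and by the first three terms when $n\geq5$.
\end{proof}

The zero at $e=0$, $n=3$ corresponds to $g=k=3$. It agrees with the vanishing of $H^3(\modm_3,\bq)$ proven by Looijenga \cite{Loo}.

\section{Faber-Zagier relations}

This section contains remarks that are not used in the proofs.

The polar coefficients of $\Omega^y_{g,0}$ restrict on $\modm_g$ to the Faber-Zagier relations \cite{PPZ}; see \cite{Jan} for the general description of tautological relations as cancellations of poles. In codimension $d$ there is one relation for each partition of $3d-g-1$ with no parts equal to $5,8,11,\dots$. The classes constructed here come from linear dependencies among these kappa polynomials.

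At $2d=g$ the bound $\dim S_{g+2}$ of Theorem~\ref{cusp} can be compared with computer calculations. For $(g,d)=(10,5)$ there are $5$ Faber-Zagier relations among $7$ monomials, and the tautological group has dimension $3$ \cite{Fab}. So there is one dependency, and $\dim S_{12}=1$. For $(g,d)=(24,12)$ there are $41$ relations, which is the number predicted by Faber's Gorenstein conjecture, but they span a space of dimension only $40$ \cite{Pix}. This is the well-known missing relation in genus $24$, and $\dim S_{26}=1$.

For $2d\leq g-2$, the formula for the number of relations proposed by Faber and Zagier \cite{Fab} agrees with the count of partitions above. This suggests that there are no dependencies in that range, and that the method of this paper gives no classes of degree $g-3$ or less. We have not proven that the odd cohomology of $\modm_g$ vanishes in those degrees, nor that equality holds in Theorem~\ref{cusp} for $k=g-1$.

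\end{document}
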